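\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\sd}{\mathsf d}
\newcommand{\sw}{\mathsf w}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Anomalous dissipation from smooth data]{Anomalous dissipation from smooth data for the unforced Navier--Stokes equations in high dimension}
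\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d\ge20$ we construct a smooth, finite energy velocity field on $\R^d$, with compactly supported vorticity, from which the Navier--Stokes equations dissipate anomalously. There is no force, the datum does not depend on the viscosity, and the conclusion holds for all small viscosities. As the viscosity vanishes, no energy is dissipated before a time $T^*$, and a fraction as close to one as we wish is dissipated immediately after it. The time $T^*$ is the blow-up time of the Euler solution. The energy is carried by a Hill vortex which is stretched, sheds its outer layers and reaches infinitely small scales in finite time. The proof combines an asymptotic stability result for this vortex, a high P\'eclet number estimate for its vorticity and a Morawetz inequality.
\end{abstract}

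\maketitle

\section{Introduction}

This paper concerns the vanishing viscosity limit of the Cauchy problem
\begin{equation}\label{NS}\tag{NS}
\begin{cases}
\partial_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad \dv u^\nu=0&\text{on }[0,T]\times\R^d,\\
u^\nu(0,\cdot)=u_{\rm in}&\text{on }\R^d.
\end{cases}
\end{equation}
We write $\|\cdot\|$ for the norm of $L^2(\R^d)$ and $H^\infty=\bigcap_mH^m(\R^d)$. Solutions with values in $H^\infty$ will be called smooth. They satisfy
\begin{equation}\label{energy}
\|u^\nu(t)\|^2+2\nu\int_0^t\|\nabla u^\nu\|^2\,dt'=\|u_{\rm in}\|^2 .
\end{equation}
The zeroth law of turbulence predicts that the second term need not vanish with $\nu$. We use the following strong form of this prediction.

\begin{df}[Anomalous dissipation from smooth data]\label{def}
A divergence free $u_{\rm in}\in H^\infty$, independent of $\nu$, dissipates anomalously by time $T$ if $\liminf_{\nu\to0}\nu\int_0^T\|\nabla u^\nu\|^2dt>0$.
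\end{df}

Our starting point is the work of Moerschell and Sorella \cite{MS}. They prove non-uniqueness for the advection--diffusion equation by carrying a scalar through infinitely many scales in finite time, so quickly that the Laplacian is a perturbation. Their velocity field is prescribed. They trace the mechanism to anomalous dissipation, and they observe that their building blocks can be made steady Euler flows. This leads to the question whether a fluid can drive such a cascade by itself, starting from a smooth state. The known examples leave a gap, which can be described as follows.
\begin{itemize}
\item For passive scalars, anomalous dissipation is known for many rough velocity fields \cite{DEIJ,CCS,AV,BSW,FM}. These fields are given in advance and are not obtained as limits of solutions of \eqref{NS}.
\item For the Navier--Stokes equations, the examples of \cite{BD,BCCDS,CP} in three dimensions and of \cite{JS} in four dimensions use forces which depend on $\nu$. The unforced examples of enhanced dissipation in \cite{JY} use data which depend on $\nu$.
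\item In Definition \ref{def} the small scales cannot be placed in the force or in the datum. The Euler solution must blow up by time $T$, see \cite{Mas}, and a positive amount of energy must then be lost.
\end{itemize}
We know of no published example satisfying Definition \ref{def}, in any dimension. Our main result provides one.

\begin{thm}\label{thmA}
Let $d\ge20$ and $\eta>0$. There are a non-zero divergence free $u_{\rm in}\in H^\infty$ with compactly supported vorticity and a time $T^*\in(0,\infty)$ with the following properties. For every sufficiently small $\nu>0$, \eqref{NS} has a smooth solution on $[0,T^*+\frac12]$, and
\begin{align*}
\lim_{\nu\to0}\,2\nu\int_0^t\|\nabla u^\nu\|^2dt'&=0&&\text{if }t<T^*,\\
\liminf_{\nu\to0}\,2\nu\int_0^t\|\nabla u^\nu\|^2dt'&\ge(1-\eta)\|u_{\rm in}\|^2&&\text{if }T^*<t\le T^*+\tfrac12 .
\end{align*}
\end{thm}

The inviscid part of the construction needs fewer dimensions. For $d\ge20$ the two theorems hold with the same $u_{\rm in}$ and $T^*$.

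\begin{thm}\label{thmB}
Let $d\ge11$ and $\eta>0$. There is a non-zero divergence free $u_{\rm in}\in H^\infty$ with compactly supported vorticity whose smooth Euler solution $u^0$ has a finite maximal time of existence $T^*$. Moreover $\|u^0(t)\|_{L^\infty}$ is comparable to $(T^*-t)^{-(d-3)/(d-10)}$, and
\[
\limsup_{t\uparrow T^*}\int_{K}|u^0(t)|^2\le\eta\|u_{\rm in}\|^2\qquad\text{for every compact }K\subset\R^d .
\]
\end{thm}

\begin{remark}
By weak--strong uniqueness, Theorem \ref{thmA} applies to every Leray--Hopf solution with this datum. The result has two limitations. It says nothing about $d=3$, and the value $20$ comes from the proof. It also uses the unboundedness of $\R^d$, because the vortex which carries the energy reaches spatial infinity at time $T^*$.
\end{remark}

We now describe the earlier work on which the proof draws. Blow-up for the three dimensional Euler equations is known for $C^{1,\alpha}$ data \cite{El}. It has recently been reported for smooth data, and also for the Navier--Stokes equations with a smooth force \cite{OA}, see \cite{LR}. A singularity need not carry energy, and in the latter construction the energy of the core tends to zero \cite{PG}. We do not use these results. The point of Theorem \ref{thmB} is the behaviour of the energy, and we claim no priority for blow-up as such.

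The mechanism is that of the eroding dipole. Childress, Gilbert and Valiant \cite{CGV} argued, by formal asymptotics and numerics, that a stretched vortex dipole keeps its energy by shedding vorticity. Growth of such flows was studied rigorously in \cite{CJ,GMT}. The symmetry class below appears in \cite{CJL}, and Khesin and Yang \cite{KY} suggested products of spheres as candidates for blow-up. Hill's vortex is orbitally stable \cite{Choi}, and the recurrence governing its linearization is due to Moffatt and Moore \cite{MoMo}. Our exponential weight follows Pego and Weinstein \cite{PW}. The reduction to a Liouville theorem and the monotonicity formula for the wake follow Martel and Merle \cite{MaMe}.

\subsection{Heuristics and idea of the proofs}
Write $\R^d=\R^{k+1}\times\R^2$, let $r$ and $s$ be the two radii, and consider flows invariant under both rotation groups. Such a flow looks like a three dimensional axisymmetric flow about the $r$-axis, with the extra volume factor $r^k$. Its vorticity divided by $r^ks$ is a scalar $q$ which solves an advection--diffusion equation.

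Let $q$ be constant on a ball of radius $\ell$ centred at $r=a\gg\ell$. This is a Hill vortex, and it moves outwards at speed $V\sim a^k\ell^2$. Its energy is of order $a^kV^2\ell^3$. If the vortex keeps its shape and its energy, then
\[
\ell\sim a^{-3k/7},\qquad \dot a\sim V\sim a^{k/7}.
\]
For $k>7$ the radius $\ell$ vanishes in finite time. The volume $a^k\ell^3$ decreases, so the vortex must lose fluid. It does so through a thin tail, which carries very little energy.

There are three difficulties. First, orbital stability is not enough: an arbitrarily small bubble of irrotational fluid at the centre would eventually fill the shrinking vortex. We show that perturbations of the boundary are swept into the tail, and that they are too weak to reverse the outflow. Second, the discarded fluid evolves in a way we cannot describe. We control only a weighted impulse of this wake, which shows that it is slow.

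Third, as in \cite{MS}, we treat diffusion as a perturbation, and this requires a large P\'eclet number $V\ell/\nu$. We therefore lose the description of the vortex before it reaches the viscous scale. At that time its speed is a negative power of $\nu$. A Morawetz inequality shows that the energy keeps moving outwards at a comparable speed, whatever the flow does. The factor $r^k$ then makes the flow so thin that viscosity removes the energy. This last step requires $k\ge17$.

\section{Preliminaries}

Throughout, $d=k+3$ with $k\ge8$. Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ depend only on $d$ unless stated otherwise. We first choose a small parameter $\e_0$, and then take $\nu$ small depending on $\e_0$. The symbol $o(1)$ denotes a quantity which is uniformly small when $\e_0$ is small. We usually write $u$ for $u^\nu$.

We use the following classical facts. For $\nu\ge0$, a datum in $H^\infty$ has a unique maximal smooth solution. For $\nu>0$ it continues as long as $\int\|u\|_{L^\infty}^2dt$ is finite, and for $\nu=0$ as long as the vorticity is bounded \cite{KP}. On compact subintervals of the lifespan of $u^0$, the solutions $u^\nu$ exist for small $\nu$ and converge to $u^0$ in every $H^m$, see \cite{Mas}.

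\smallskip\noindent\emph{The reduced equations.}
We consider $O(k+1)\times O(2)$-equivariant fields $u=u_re_r+u_se_s$, and set $\xi=(\partial_ru_s-\partial_su_r)/s$. We regard functions of $(r,s)$ as functions of $x=(r,y)\in(0,\infty)\times\R^4$, with $s=|y|$. The symbols $dx$, $\Delta_5$ and the $L^p$ norms of $\xi$ refer to this space. With $D_t=\partial_t+u_r\partial_r+u_s\partial_s$, the equations \eqref{NS} become
\begin{equation}\label{red}
\begin{gathered}
D_t\xi=\frac{ku_r}{r}\xi+\nu\mathcal A\xi,\qquad-\mathcal A\phi=\xi,\qquad\mathcal A=\Delta_5+\frac kr\partial_r-\frac k{r^2},\\
u_r=2\phi+s\partial_s\phi,\qquad u_s=-sv,\qquad v=\partial_r\phi+\frac kr\phi .
\end{gathered}
\end{equation}
If $\xi_i$ is a part of $\xi$, then $\phi_i,u_i,v_i$ denote the fields it generates. Integration by parts gives $\|u\|^2=c_d\int r^k\xi\phi\,dx$ and $\|\nabla u\|^2=c_d\int r^k\xi^2dx$. For a weight $G(t,r)$ it gives
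\begin{equation}\label{moment}
\frac d{dt}\int G\xi\,dx=\int\Big[D_tG-2Gv+\nu\Big(\partial_r^2G-\frac kr\partial_rG\Big)\Big]\xi\,dx .
\end{equation}

The function $\phi/r$ is the Newtonian potential of $\xi/r$ in $\R^{k+3}\times\R^4$. Let $N(x)=(8\pi^2|x|^3)^{-1}$ and $\varrho=|x-x'|$. Integrating over the angles in $\R^{k+3}$, we find $\phi(x)=\int\Gamma(x,x')\xi(x')dx'$, where
\begin{equation}\label{green}
\Gamma=\Big(\frac{r'}r\Big)^{k/2}N(x-x')\,H\Big(\frac{\varrho^2}{4rr'}\Big),\qquad
H(\lambda)=c_k\int_0^\infty\frac{\sigma^{k+1}(1-\lambda\sigma^2)_+^{k/2}}{(1+\sigma^2)^{(k+5)/2}}\,d\sigma .
\end{equation}
Here $H(0)=1$, $H\simeq(1+\lambda)^{-1-k/2}$ and $|H'|\lesssim H/(1+\lambda)$. Hence $r^k\Gamma$ is symmetric in $(x,x')$ and
\begin{equation}\label{ker}
\Gamma\simeq\frac{r\,r'^{\,k+1}}{\varrho^3(\varrho+r+r')^{k+2}},\qquad|\nabla_y\Gamma|\lesssim\frac\Gamma\varrho,\qquad\partial_r\Gamma=\frac{r-r'}{\varrho^2}\,\Gamma\,\Xi+O\Big(\frac\Gamma r\Big),
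\end{equation}
with $\Xi$ bounded and symmetric. In particular $\Gamma\lesssim\varrho^{-3}$ and $|\nabla\Gamma|+\Gamma/r\lesssim\varrho^{-4}$.

Let $\sd$ be the distance between $(r,s)$ and $(r',s')$. The average of $\varrho^{-4}$ over the directions of $y'$ is $\lesssim\sd^{-1}(\sd+s')^{-3}$. Therefore
\begin{equation}\label{BS}
|\phi|+|u|\lesssim\int\frac{s'^3|\xi(r',s')|}{\sd\,(\sd+s')^2}\,dr'ds'\lesssim\|\xi\|_\infty^{1/5}\|\xi\|_2^{4/5}\le\|\xi\|_\infty^{3/5}\|\xi\|_1^{2/5},
\end{equation}
compare \cite{FS}. For the middle inequality, normalize both norms to $1$ by scaling, split at $\sd=1/(1+s)$, and use Cauchy--Schwarz in the outer part.

\smallskip\noindent\emph{The transported scalar.}
Fix a smooth positive function $J$ with $J=r$ near $0$ and $J=r^k$ for $r\ge1/4$. Define $q$ by $\xi=15\e_0^{-2}J(r)\,q$. Then $q$ is smooth on $\R^{k+3}\times\R^4$ and
\begin{equation}\label{qeq}
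(D_t-\nu\cL)q=cq,\qquad\cL=\Delta_5+\Big(\frac kr+\frac{2J'}J\Big)\partial_r,\qquad c=\Big(\frac kr-\frac{J'}J\Big)u_r+\nu\frac{\mathcal AJ}J .
\end{equation}
For $r\ge1/4$ we have $c=2k(k-1)\nu/r^2$. Our data satisfy $0\le q(0)\le1$, so $q\ge0$.

We call $q$ \emph{negligible} on a set if $q\le\nu^{10}\langle x\rangle^{-10d}$ there. By the Newtonian representation, a negligible part generates fields $\phi$, $\nabla\phi$, $u$, $u_r/r$ and $v$ of size at most $\nu^9\langle x\rangle^{-k-4}$. All lengths, speeds and rates below lie between $\nu$ and $\nu^{-1}$, so we omit these contributions from the estimates.

Let $n=\nu^{-1/10}$. We call $b(t,x)$ a \emph{barrier} if, on $\{1\le b\le2\}$, it is $C^1$ in time and $C^{1,1}$ in space, $|\nabla b|\le\nu^{-1}$, and
\begin{equation}\label{bar}
D_tb\le-\nu\big(n|\nabla b|^2+|\cL b|\big).
\end{equation}
Let $\Theta(b)=(e^{n(2-b)}-1-n(2-b))/(e^n-1-n)$ on $[1,2]$, extended by $1$ to the left and by $0$ to the right. On $[1,2]$ we have $\Theta''=n|\Theta'|+n^2/(e^n-1-n)$, and the only corner of $\Theta$ is concave. Thus every barrier satisfies
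\begin{equation}\label{super}
(D_t-\nu\cL)\Theta(b)\ge-e^{-n/2}.
\end{equation}
This replaces the comparison between stochastic and Lagrangian flows in \cite{MS}.

Let $c_0\in(0,1)$ be a constant depending only on $d$, to be fixed in Section \ref{sec:end}, and let $\cC=\{r\ge\frac12,\ s\le c_0r\}$. We call the solution \emph{confined} if $q\le2$ everywhere and $q$ is negligible outside $\cC$.

\begin{lem}[Confinement]\label{lem:conf}
Let $q(0)$ have compact support in $\{r\ge0.9,\ s\le c_0r/4\}$ and let $T\le5$. Suppose that on $[0,T)$ the solution is smooth and confined, and that
\begin{equation}\label{confhyp}
\int_\cC r^{k-1}\xi\,dx\le\e_0^{2.99},\qquad\int_{\cC\cap\{r\le0.9\}}\xi\,dx\le\e_0^{3.9}.
\end{equation}
Then it is smooth and confined on a strictly longer interval. On $[0,T]$ we have $q\le1+C\nu$ and $q\le\exp(2\nu^{-1}-\langle x\rangle)$.
\end{lem}

\begin{proof}
Apply the $L^2$ bound in \eqref{BS} to the dyadic pieces $r\simeq2^j$ of $\xi$. We obtain
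\[
\|u\|_{L^\infty}\lesssim1+\e_0^{-2/5}\sum_{j\ge-1}2^{-jk/5}\|\nabla u\|^{4/5}.
\]
By \eqref{energy} the solution continues past $T$, and $\int_0^T\|u\|_{L^\infty}dt\le\nu^{-1}$. On $\{r\le1/4\}$, \eqref{ker} gives $|u_r|/r\lesssim\int_\cC\xi\,dx\le1$. Hence $c\le C$, and the exponential bound follows by comparison with $C\exp(Ct+\int_0^t\|u\|_{L^\infty}-\langle x\rangle)$.

We claim that $u=o(1)$ on $\{r\le0.8\}\cup\{s\ge c_0r/4\}$. By \eqref{BS}, sources at distance $\sd\ge c_0/20$ contribute $O(\e_0^{2.99})$, and sources with $r'\le0.9$ contribute $O(\e_0^{0.36})$. The remaining sources matter only if $s\simeq r\simeq s'\simeq r'$. Their planar vorticity $s'\xi$ is $\lesssim\e_0^{-2}r^{k+1}$ and has integral $\lesssim\e_0^{2.99}r^{-k-1}$ in $dr'ds'$. They contribute at most the geometric mean of these two bounds, which is $O(\e_0^{0.49})$.

It follows that $10(0.9-r)-t/5$ is a barrier, and that $4s/(c_0r)-t/5$ is a barrier on $\{r\ge1/2\}$. Use \eqref{super} and the maximum principle, first in the whole space and then in $\{r\ge1/2\}$. This gives $q\lesssim e^{-n/2}$ outside $\cC$. Together with the exponential bound, it shows that $q$ is negligible there with a factor $2$ to spare. The maximum principle in $\{r\ge1/4\}$ now gives $q\le1+C\nu$. These strict inequalities persist for a short time.
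\end{proof}

\section{The initial velocity field}

\subsection{Main ideas of the construction}
We describe the vortex in a frame which follows its centre and its radius. In this frame the geometry is flat up to terms of order $\e=\ell/a$. We correct the boundary of Hill's vortex at order $\e$. The corrected boundary opens at the rear into a tail of radius $\simeq\sqrt\e$, and the initial datum is a smoothed indicator function of the region it bounds. The distance from this profile is measured with a weight which decreases from front to rear. It therefore decays as perturbations are swept backwards.

\subsection{Building block}
For $p=(z,\hat y)\in\R\times\R^4$ put
\[
R=|p|,\qquad\omega=p/R,\qquad\hat s=|\hat y|,\qquad\mu=z/R,\qquad\vt=\sqrt{1+\mu}.
\]
Thus $\vt$ is comparable to the distance of $\omega$ from the rear pole of $S^4$. All functions depend only on $(R,\mu)$. A potential $\phi$ generates the flat velocity $U[\phi]=(2\phi+\hat s\partial_{\hat s}\phi,-\hat s\partial_z\phi)$. This field is divergence free for the measure $dm=\hat s\,d\hat s\,dz=R^2dR\,d\mu$, and its radial component is
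\[
\cT\phi=-\partial_\mu\big((1-\mu^2)\phi\big).
\]
For any field $w=(w_z,w_s)$ we have
\begin{equation}\label{mudot}
w\cdot\nabla\mu=(1-\mu^2)\big(w_z/R-\mu\,w_s/\hat s\big).
\end{equation}

Hill's vortex has the potential $\phi_H=15N*\one_{R<1}$, equal to $(5-3R^2)/2$ for $R\le1$ and to $R^{-3}$ for $R\ge1$. It moves at speed $2$, and its velocity in the moving frame is $w_H=U[\phi_H-1]$. Set $Y(R)=R^2(1-\phi_H)/3$ and $\varpi=3Y'/R^2$. Then $Y\in C^{1,1}$, $Y(1)=0$, $Y'(1)=1$, and $Y'>0$ on $[0.8,\infty)$. For $R\ge1$ we have $\varpi=2R^{-1}+R^{-4}$. Finally,
\begin{equation}\label{hill}
w_H\cdot\nabla Y=-2\mu\varpi Y,\qquad w_H\cdot\nabla\mu=-(1-\mu^2)\varpi .
\end{equation}

Let $Sh(\omega)=\int_{S^4}N(\omega-\omega')h(\omega')d\omega'$. The eigenfunctions of $S$ are the Gegenbauer polynomials $C_j=P_{j+1}'$, where $P_j$ are the Legendre polynomials, and the eigenvalues are $1/(2j+3)$. A small displacement $R=1+h(\mu)$ of the boundary evolves under
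\[
L=-3\cT(1-5S).
\]
We work in $\cH=L^2((-1,1);(1+\mu)^2d\mu)$. This is the space of zonal functions in $L^2(S^4;\sw\,d\omega)$, where $\sw=(1+\mu)/(1-\mu)$. The functionals $m_i(h)=\int\mu^ih\,(1-\mu^2)d\mu$, $i=0,1$, are continuous on $\cH$.

Let $\cS=\{0.9\le R\le2\}$. For bounded $f$ supported in $\cS$ define
\[
\cQ(f)=\int\sw\,\varpi\,\cT(N*f)\,f\,dp .
\]

\begin{lem}\label{lem:HS}
We have $\cQ(f)=\iint K(p,p')f(p)f(p')\,dp\,dp'$, where $K$ is continuous for $\omega\ne\omega'$ away from the axis and $|K|\lesssim(\sw+\sw')|\omega-\omega'|^{-3}$. This majorant defines a Hilbert--Schmidt form on $\cH$. The same representation holds for $\langle\cT Sh,h\rangle_\cH$, with both points on the sphere.
\end{lem}

\begin{proof}
We have $\cT=2\mu+(\mu p-Re_z)\cdot\nabla$. The field $A=\sw\varpi(\mu p-Re_z)$ satisfies $|A|\lesssim\sw\hat s$ and $|\nabla A|\lesssim\sw$. Distinguishing whether $|p-p'|\le\max(\hat s,\hat s')/2$ or not, we get $|A(p)-A(p')|\lesssim(\sw+\sw')|p-p'|$. Since $\nabla N$ is odd, symmetrization gives $K$ and its bound.

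Write $\mu=\cos\theta$. The zonal average of $|\omega-\omega'|^{-3}$ is at most
\[
\bar N=C\big(\sin\theta+\sin\theta'+|\theta-\theta'|\big)^{-3}\log\frac4{|\theta-\theta'|}.
\]
The function $(\sw/\sw')\bar N^2\sin^3\theta\sin^3\theta'$ is bounded by a multiple of the square of this logarithm. It is therefore integrable in $d\theta\,d\theta'$.
\end{proof}

\begin{lem}[Linear damping]\label{lem:lin}
Let $h:(-\infty,0]\to\cH$ be bounded and weakly continuous. Suppose that
\begin{equation}\label{lin}
\partial_\tau h=Lh-m_0(h)-m_1(h)\mu
\end{equation}
in distributions on $(-\infty,0)\times(-1,1)$. Then $h=0$.
\end{lem}

\begin{proof}
Write the operator in \eqref{lin} as $L_0+B$, with $L_0=-3\cT$. Put $\mu=-\tanh3\sigma$ and $f=(1-\mu^2)h$. Then $L_0$ becomes $-\partial_\sigma$ and $\|h\|_\cH^2=3\int e^{-6\sigma}f^2d\sigma$. Hence $L_0$ generates a group of norm $e^{-3\tau}$ which preserves $C_c^\infty(-1,1)$.

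The operator $B$ is bounded on $\cH$. Indeed, $\nabla S$ is a Calder\'on--Zygmund operator on $S^4$, and $\sw$ is an $A_2$ weight, since it behaves like the distance to the poles to the power $\pm2$; see \cite[Ch.~V]{St}. By Lemma \ref{lem:HS} the symmetric part of $B$ is compact. Thus $L_0+B$ is a compact perturbation of the generator of an exponentially decaying semigroup. Its semigroup then decays exponentially, unless there is an eigenvalue $\lambda$ with $\re\lambda\ge0$; see \cite[Section V.3]{EN}. By Duhamel's formula $h$ is an orbit of this semigroup. It remains to exclude such eigenvalues.

Let $h\in\cH$ be an eigenfunction with $\re\lambda\ge0$. Put $n_j=\int C_j^2(1-\mu^2)d\mu=2(j+1)(j+2)/(2j+3)$, and let $h_j=n_j^{-1/2}\int hC_j(1-\mu^2)d\mu$. Legendre's equation gives $\cT C_j=\frac12n_j(C_{j+1}-C_{j-1})$. Define
\[
x_j=\sqrt{n_j}\,\frac{2j-2}{2j+3}\,h_j,\qquad c_j=n_j\frac{2j-2}{2j+3}=(j-1)\big(1-(2j+3)^{-2}\big).
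\]
The eigenvalue equation implies
\begin{equation}\label{rec}
x_1=0,\qquad x_{j+1}-x_{j-1}=\frac{2\lambda}{3c_j}x_j\quad(j\ge2).
\end{equation}
Multiplying by $\bar x_j$ and summing, we get
\begin{equation}\label{flux}
\re(x_{j+1}\bar x_j)=\tfrac23\re\lambda\sum_{i=2}^j|x_i|^2/c_i\ge0 .
\end{equation}

Let $p_j$ be the orthonormal Jacobi polynomials for the measure $(1+\mu)(1-\mu^2)d\mu$. By \cite[(4.5.4)]{Sz}, $(1+\mu)p_j=A_jn_j^{-1/2}C_j+B_jn_{j+1}^{-1/2}C_{j+1}$ with positive coefficients $A_j,B_j\simeq1$. Bessel's inequality gives $\sum|A_jh_j+B_jh_{j+1}|^2\le2\|h\|_\cH^2$. By \eqref{flux} the cross terms with $j\ge2$ are non-negative. Therefore $\sum|x_j|^2/j<\infty$.

Suppose that $x_2\ne0$. If $\re\lambda>0$, then \eqref{flux} bounds $|x_jx_{j+1}|$ from below, which is a contradiction. If $\re\lambda=0$, put $\theta_j=\im\lambda/(3c_j)$ and $E_j=|x_j|^2+|x_{j+1}|^2-2\theta_j\im(x_{j+1}\bar x_j)$. Then \eqref{rec} gives
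\[
E_j-E_{j-1}=2(\theta_{j-1}-\theta_j)\im(x_j\bar x_{j-1})=O(j^{-2})E_{j-1}
\]
for large $j$, with a constant depending on $\lambda$. So $E_j$ is bounded from below, which is again a contradiction.

Hence $x_j=0$ for all $j\ge2$, and $h$ is affine in $\mu$. Since $L1=4\mu$ and $L\mu=0$, the operator in \eqref{lin} is triangular on affine functions, with eigenvalues $-4/3$ and $-4/15$. This concludes the proof.
\end{proof}

We now define the first order correction of the boundary. Let
\[
g_0=\frac1{1+\mu}-\frac32+\frac52\mu=\sum_{j\ge2}\frac{(-1)^j(2j+3)}{(j+1)(j+2)}C_j,\qquad h_*=\frac{4k}{63}(1-5S)^{-1}g_0,
\]
where the inverse is taken on the modes $j\ge2$. Differentiating $(1-\mu^2)g_0$, we find
\begin{equation}\label{corr}
Lh_*+\frac{2k}7(5\mu^2-2\mu-1)=0 .
\end{equation}
Partial fractions and the generating function of the $C_j$ give
\[
\frac{63}{4k}h_*=g_0+\int_0^1\Big(\frac{25}{12t^2}-\frac54-\frac{5t}6\Big)\Big((1+2t\mu+t^2)^{-3/2}-1+3t\mu\Big)dt .
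\]
The first factor in the integral vanishes at $t=1$, and $1+2t\mu+t^2=(1-t)^2+2t\vt^2$. Hence $h_*$ is smooth on $(-1,1]$ and
\begin{equation}\label{hstar}
\Big|\partial_\mu^i\Big((1+\mu)h_*-\frac{4k}{63}\Big)\Big|\lesssim\vt^{1-2i},\qquad i=0,1,2 .
\end{equation}
In particular $|\cT h_*|\lesssim\vt^{-1}$. The positivity of the constant $4k/63$ means that fluid leaves the vortex at the rear.

\subsection{The choice of the parameters}
Given a position $a(t)$ and a radius $\ell(t)$, we set
\begin{equation}\label{par}
\begin{gathered}
\e=\frac\ell a,\qquad V=\frac{\ell^2a^k}{\e_0^2},\qquad\hat\nu=\frac\nu{V\ell},\qquad p=\Big(\frac{r-a}\ell,\frac y\ell\Big),\qquad d\tau=\frac V\ell\,dt,\\
D=\e^{-0.18},\qquad\Lambda=\e^{1.515},\qquad\kappa=\frac{4k}7+0.99 .
\end{gathered}
\end{equation}
For $R\ge0.8$ define
\[
Z=Y(R)-\e h_*(\mu),\qquad\zeta=(1+\mu)Z,\qquad b=\e^{-1.005}\big(1+\mu+\e^{3/2}\big)^{1/400}\zeta .
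\]
By \eqref{hstar}, $\zeta\le-c\e$ on $\{R=0.8\}$ and on $\{\mu=-1\}$. We put $\zeta=b=-\infty$ for $R<0.8$. The reference profile is $q^*=\one_{\zeta<0}$, and $\tilde q=q-q^*$.

We call $\cB=\{|b|\le2,\ z\ge-D\}$ the \emph{band}. By \eqref{hstar}, on $\cB$ we have
\begin{equation}\label{band}
|\zeta|\le\e^{1.001},\qquad|Y|\lesssim\e\vt^{-2},\qquad R\ge1-C\e,\qquad R^2\vt^2\gtrsim\e .
\end{equation}
Moreover, the set $\{b\le2,\ R\ge3/2\}$ lies in the tube $\{z<0,\ \hat s^2\lesssim\e\}$.

Let $h=\int_{0.9}^2\tilde q\,dR$. We determine $(a,\ell)$ by $a(0)=1$, $\ell(0)=\e_0$ and
\begin{equation}\label{mod}
\dot a=V(2+\alpha),\qquad\dot\ell=-V\beta,\qquad\alpha=\frac{4k}7\e+m_1(h),\qquad\beta=\frac{6k}7\e-m_0(h).
\end{equation}
The right-hand side is continuous in $(t,a,\ell)$, and we take any maximal solution. In the variables $(\tau,p)$ the material derivative is
\[
D_\tau=\partial_\tau+w\cdot\nabla,\qquad w=u/V-(2+\alpha)e_z+\beta p .
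\]

\subsection{The construction of the velocity field}
Let $q(0)$ be any smooth function of $(z,\hat y)$, radial in $\hat y$ and with values in $[0,1]$, such that
\[
q(0)=1\ \text{ on }\{\zeta\le-\e_0^2,\ z\ge-D\},\qquad q(0)=0\ \text{ on }\{\zeta\ge\e_0^2\}\cup\{z\le-2D\}.
\]
Let $u_{\rm in}$ be the corresponding velocity. It belongs to $H^\infty$, its vorticity has compact support, and $\|u_{\rm in}\|^2\simeq\e_0^3$.

Fix a smooth $\chi(R)\in[0,1]$ supported in $(0.8,3)$, equal to $1$ on $[0.9,2]$ and non-increasing on $[2,3]$. Fix a smooth $\chi_1(z)\ge0$ which vanishes for $z\ge-3$ and equals $1+1/|z|$ for $z\le-4$. The \emph{deficit} and the \emph{impulse of the wake} are
\[
\cD=\int F\tilde q\,dm,\quad F=\chi(R)(1+\mu)\zeta,\qquad\qquad I=\int\chi_1(z)\,r^{k+\kappa}\xi\,dx .
\]
At time zero, $\cD\lesssim\e_0^4$ and $I\lesssim\e_0^4$.

\begin{prop}\label{prop}
If $\e_0$ is small and $\nu$ is small depending on $\e_0$, there is $t_\nu<4$ with the following properties. The solution is smooth on $[0,t_\nu]$. We have $\hat\nu\le\e^{3.05}$ on this interval, with equality at $t_\nu$. Throughout $[0,t_\nu]$:
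\begin{enumerate}
\item[(P1)] $a\ge1$ and $\frac12\le\ell a^{3k/7}/\e_0\le2$;
\item[(P2)] $\cD\le\Lambda^2$;
\item[(P3)] in $\{z\ge1-D\}$, $|q-1|\le\e^{3.04}$ where $b\le-2$, and $q$ is negligible where $b\ge2$;
\item[(P4)] $I\le\e_0^{3.99}$;
\item[(P5)] the solution is confined.
\end{enumerate}
In fact $I\lesssim\e_0^4$, $\dot a=(2+o(1))V$ and $V=(1+o(1))a^{k/7}$.
\end{prop}

\section{Proof of Proposition \ref{prop}}

We argue by continuity. We assume that (P1)--(P5) and $\hat\nu\le\e^{3.05}$ hold up to a time $T\le4$, and we improve (P1)--(P5).

\subsection{The scale and the wake}
By (P3), (P5) and \eqref{band} we have $|h|\lesssim\e^{1.001}\vt^{-2}$, so $m_i(h)=O(\e^{1.001})$. Hence $\dot a=(2+o(1))V$, $\beta>0$ and $\partial_\tau\e=O(\e^2)$. Moreover,
\[
\partial_\tau\log(\ell a^{3k/7})=m_0(h)+\tfrac{3k}7\e\alpha=O(\e^{1.001}).
\]
Since $d\tau\simeq da/(\e a)$ and $\e\simeq\e_0a^{-1-3k/7}$, this integrates to
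\begin{equation}\label{law}
\ell=(1+o(1))\e_0a^{-3k/7},\qquad V=(1+o(1))a^{k/7},\qquad a^kV\ell^3\simeq\e_0^3/V .
\end{equation}
This improves (P1) and gives $T\le(7+o(1))/(2k-14)<4$. As $\e\lesssim V\ell\le1$, we also have $\nu\le\hat\nu\lesssim\nu^{3/4}$.

Let $\xi_1=\xi\one_{z>-3}$ and $\xi_2=\xi\one_{z\le-3}$. By (P3), for each fixed $z_0$ we have
\begin{equation}\label{near}
\int_{-z_0\le z\le-3}r^{k+\kappa}\xi\,dx\le C(z_0)\,a^{k+\kappa}V\ell^3\e^2\lesssim C(z_0)\,\e_0^4\,\e\,a^{-0.01}.
\end{equation}
With (P4), this gives
\begin{equation}\label{masses}
\int r^k\xi_1\,dx\lesssim\e_0^3/V,\qquad\int r^{k+\kappa}\xi_2\,dx\lesssim\e_0^{3.99}.
\end{equation}
Thus \eqref{confhyp} holds. Lemma \ref{lem:conf} continues the solution, improves (P5), and gives $q\le1+C\nu$. Next apply the $L^1$ bound in \eqref{BS} to the dyadic pieces of $\xi_2$. Since $\kappa>k/2$,
\begin{equation}\label{slow}
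|\phi_2|+|u_2|\lesssim\e_0^{0.39}\sum_{j\ge-1}2^{j(k-2\kappa)/5}\lesssim\e_0^{0.39}.
\end{equation}

\begin{lem}\label{lem:wake}
We have $I\lesssim\e_0^4$ on $[0,T]$.
\end{lem}

\begin{proof}
Use \eqref{moment} with $G=r^kg$ and $g=\chi_1(z)r^\kappa$. On the support of $\xi_2$, \eqref{ker} gives
\[
|u_1|\lesssim V|z|^{-3},\qquad|v_1|+|u_{1,r}|/r\lesssim(V/\ell)|z|^{-4}.
\]
By \eqref{slow} and $\beta>0$, we have $D_\tau z\le-1$ for $z\le-z_0$, if $z_0$ is a large constant. In that region the term containing $\chi_1'$ is at most
\begin{equation}\label{good}
-\frac V\ell\int_{z\le-z_0}z^{-2}r^{k+\kappa}\xi\,dx .
\end{equation}
Increasing $z_0$, we can absorb in \eqref{good} the terms containing $v_1$ and $u_{1,r}/r$ in that region. The viscous term has integrand $\lesssim(\nu+\hat\nu V\ell^{-1}z^{-2})r^{k+\kappa}\xi_2$. The terms with $u_{2,r}/r$ and $\phi_2/r$ are $O(I)$.

It remains to estimate $-2\int G\xi_2\,\partial_r\phi_2\,dx$. For two points with $z,z'\le-3$,
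\[
\frac{|g(r)-g(r')|}{|r-r'|}\lesssim W(r)+W(r'),\qquad W=r^{\kappa-1}+\frac{r^\kappa}{\ell z^2},
\]
because $|\chi_1(z)-\chi_1(z')|\lesssim|z-z'|/|zz'|$. We symmetrize, using the last formula in \eqref{ker}. The term is then bounded by
\[
C\int Wr^k\xi_2\phi_2\,dx\le o(1)\int Wr^k\xi_2\,dx .
\]
For $z\le-z_0$, this and the viscous term are controlled by $CI$ and \eqref{good}.

All contributions from $-z_0\le z\le-3$ are at most $CV/\ell$ times \eqref{near}. We obtain $\dot I\le CI+C\e_0^4\,\dot a\,a^{-1.01}$, and the claim follows.
\end{proof}

\subsection{The velocity on the band}
Let $\tilde\phi=15N*(\tilde q\one_\cS)$ and
\[
E=|w_z-w_{H,z}|+|w_s-w_{H,s}|/\hat s .
\]

\begin{lem}\label{lem:vel}
On $\cB\cap\{R\ge3\}$ we have $E\lesssim\e^{0.198}$. On $\cB\cap\{R\le3\}$ we have $E+|\tilde\phi|+|\nabla\tilde\phi|\lesssim\e^{2/3}\vt^{-1}\lesssim\e^{1/6}$, and
\begin{equation}\label{Zeq}
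D_\tau Z=-2\mu\varpi Z+Y'\big(\cT\tilde\phi-m_0(h)-m_1(h)\mu\big)+O(\e^{1.52}\vt^{-3}).
\end{equation}
\end{lem}

\begin{proof}
In the variables $p$ we have $\phi/V=15\int N(p-p')\mathcal F(p,p')q(p')\,dp'$, with
\[
\mathcal F=(1+\e z')^{3k/2}(1+\e z)^{-k/2}H .
\]
For $R'\le2$ and $R\lesssim D$ we have $\mathcal F=1+\frac12k\e(3z'-z)+O(\e^2R^2)$, and this expansion may be differentiated once. Up to an error $O(\e^{3.04})$, we split $q$ into the far wake, the tube, the ball and a thin layer.

\smallskip\noindent\emph{The far wake, $z<1-D$.}
By \eqref{masses} and \eqref{law}, the part with $r\ge a/2$ has a bounded density in the variables $p$, of total mass $\lesssim\e_0^{-0.01}\e\,a^{0.01}\lesssim\e^{0.99}$. Its potential and gradient are therefore $O(\e^{0.99/5})$ on $\cB$. For $R\le3$ they are $O(\e^{0.99}D^{-3})=O(\e^{1.53})$. For the part with $r\le a/2$, \eqref{ker} gives a potential $\lesssim\e_0^{3.99}a^{-k-4}\lesssim\e^2V$, and the gradient in $p$ is smaller.

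\smallskip\noindent\emph{The tube, $R>2$ and $z\ge1-D$.}
Its radius is $O(\sqrt\e)$. On $\cB$ its potential is $O(\e)$ and the gradient is $O(\sqrt\e)$. For $R\le3$ they are $O(\e^2\vt^{-2})$ and $O(\e^2\vt^{-3})$.

\smallskip\noindent\emph{The ball, $R<1$.}
Its contribution to $E$ is $O(\e)$. For $R\le3$ its potential is $\phi_H+k\e\phi_1+O(\e^2)$ in $C^1$, where
\[
\phi_1=\tfrac{45}2N*(z\one_{R<1})-\tfrac12z\phi_H\in C^{1,1}.
\]
Since $N*(z\one_{R<1})=z/(35R^5)$ for $R\ge1$, we have $\phi_1=\mu/7$ on the unit sphere. The term $k\phi/r$ in $v$ adds $-k\e(1-\mu^2)$ to the radial velocity there. Adding the motion of the frame, the radial velocity due to the ball and the frame is
\begin{equation}\label{ball}
w_H\cdot\nabla R+\frac{2k\e}7(5\mu^2-2\mu-1)-m_0(h)-m_1(h)\mu+O(\e^2\vt^{-2}).
\end{equation}
The frame contributes $O(\e D)$ to $E$.

\smallskip\noindent\emph{The layer, $(q^*-\one_{R<1})\one_{R\le2}+\tilde q\one_\cS$.}
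Its total variation is $O(\e)$, which suffices for $R\ge3$. Let $R\le3$, and put $e=\min(1,\e\vt^{-2})$ and $\delta=|\omega-\omega'|$. Up to the error already mentioned, both summands are supported in $|R'-1|\lesssim e'$. We use the elementary bound
\begin{equation}\label{comp}
\int_{S^4}\vt'^{-\sigma_1}\delta^{-\sigma_2}d\omega'\lesssim\vt^{4-\sigma_1-\sigma_2}\qquad(\sigma_1,\sigma_2<4<\sigma_1+\sigma_2).
\end{equation}
Integrating along rays, the flat potential of either summand and its gradient are bounded by
\[
\int\min(e'\delta^{-4},\delta^{-3})\,d\omega'\le\int e'^{2/3}\delta^{-11/3}d\omega'\lesssim\e^{2/3}\vt^{-1}.
\]
This proves the bounds on $E$ and $\tilde\phi$. It also shows that the curvature corrections for the layer are $O(\e^{5/3}\vt^{-1})$.

Let $f=(q^*-\one_{R<1})\one_{R\le2}$. We claim that
\begin{equation}\label{layer}
\cT(N*f)(p)=\e\,\cT Sh_*(\mu)+O(\e^{5/3}\vt^{-3}).
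\end{equation}
The function $f$ is the signed indicator of the region between $R=1$ and $R=R_*(\mu)=\min(2,Y^{-1}(\e h_*))$. By \eqref{hstar},
\[
\int_1^{R_*}R^4dR=\e h_*+O(\e\vt^{-2}e),\qquad R_*^4\nabla_\omega R_*=\e\nabla_\omega h_*+O(\e\vt^{-3}e).
\]
The kernels $N(p-p')$ and $N(\omega-\omega')$ are $O(\delta^{-3})$ and differ by $O(\delta^{-4}(e+e'))$. So they differ by $O(\delta^{-11/3}(e+e')^{2/3})$, and \eqref{comp} gives
\begin{equation}\label{layer2}
|N*f-\e Sh_*|\lesssim\e^{5/3}\int\vt'^{-2}\big(\vt^{-4/3}+\vt'^{-4/3}\big)\delta^{-11/3}d\omega'\lesssim\e^{5/3}\vt^{-3}.
\end{equation}
To estimate angular derivatives, split the source by a smooth angular cut-off into parts with $\vt'\le\vt/2$ and $\vt'\ge\vt/4$. For the first part, differentiate the kernel. For the second, differentiate the source, which is possible because rotations commute with convolution. In both cases we obtain the integral in \eqref{layer2} with an extra factor $\vt^{-1}$. The angular derivative in $\cT$ has a coefficient $O(\vt)$, so \eqref{layer} follows.

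\smallskip
We add the four contributions and use \eqref{corr}:
\[
w\cdot\nabla R=w_H\cdot\nabla R+3\e\,\cT h_*+\cT\tilde\phi-m_0(h)-m_1(h)\mu+O(\e^{1.52}\vt^{-3}).
\]
By \eqref{mudot} and \eqref{hill}, this gives \eqref{Zeq} with three further terms:
\[
\e\varpi(R^2-1)\cT h_*,\qquad O\big(\e(1-\mu^2)|h_*'|E\big),\qquad O(\e^2|h_*|).
\]
By \eqref{hstar} and \eqref{band}, each of them is $O(\e^{5/3}\vt^{-3})$.
\end{proof}

\subsection{Confinement of the boundary layer}
Here we improve (P3). We have $\zeta\tilde q\ge0$, except where $1<q\le1+C\nu$. Hence (P2) gives
\begin{equation}\label{coerc}
\int|F\tilde q|\,dm\le\cD+C\nu\lesssim\Lambda^2 .
\end{equation}
Let $\bar h(\mu)=\int\chi|\tilde q|\,dR$. Since $|\tilde q|\le2$ and $\partial_RZ\ge c$, we have $\bar h^2\lesssim\int\chi|Z\tilde q|\,dR$. Thus
\begin{equation}\label{hbar}
\|h\|_\cH+\|\bar h\|_\cH+|m_0(h)|+|m_1(h)|\lesssim\Lambda .
\end{equation}

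We next show that on $\cB\cap\{R\le3\}$,
\begin{equation}\label{sup}
\vt^2|U[\tilde\phi]|\lesssim\e^{1.01}|\log\e| .
\end{equation}
The first bound in \eqref{BS} also holds for the flat kernel. Since $\vt\lesssim\vt'+\sd$ and $\hat s'\lesssim\vt'$, it bounds the left side by $\int f\,\sd^{-1}d\hat s'dz'$, where $f=\vt'^2\hat s'|\tilde q|\one_\cS\lesssim1$. Let $\lambda=\e^{1.01}$. On $\{|\zeta|\le\lambda\}$ the integral of $f$ along each ray is $O(\lambda)$, so this set contributes $O(\lambda|\log\lambda|)$. On $\{|\zeta|>\lambda\}$ the integral of $f$ is $O(\Lambda^2/\lambda)=O(\lambda^2)$ by \eqref{coerc}, so this set contributes $O(\lambda)$. This proves \eqref{sup}.

We claim that on the whole band
\begin{equation}\label{zetaeq}
D_\tau\zeta=-(1+\mu)\varpi\zeta+O(\varpi\e^{1.009}),\qquad D_\tau\mu=-(1-\mu^2)\varpi(1+o(1)).
\end{equation}
The second formula follows from \eqref{mudot} and Lemma \ref{lem:vel}, because $\varpi\gtrsim\e^{0.18}$. For $R\le3$ the first follows from \eqref{Zeq}, \eqref{hbar}, \eqref{sup} and $\vt\gtrsim\sqrt\e$. For $R\ge3$ we write
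\[
\zeta=\frac{\hat s^2(1-R^{-3})}{3(1-\mu)}-\e(1+\mu)h_* .
\]
The numerator is constant along $w_H$, and $\hat s^2+\vt^2\lesssim\e$. Therefore $D_\tau\zeta=O(\e^{1.198})$, which is sufficient.

On $\cB$ we have $1+\mu\gtrsim\e^{1.36}\gg\e^{3/2}$. Where $1\le|b|\le2$ we also have $|\zeta|\gtrsim\e^{1.005}$, so \eqref{zetaeq} gives
\[
D_\tau\log|b|=-(1+\mu)\varpi-\tfrac1{400}(1-\mu)\varpi+o(1)\varpi\le-c\,\e^{0.18}.
\]
In the variables $p$ we have $|\nabla b|^2+|\nabla^2b|\lesssim\e^{-2.01}$. Since $n\hat\nu\e^{-2.19}\le n\hat\nu^{1/4}$ is small, both $b$ and $-b$ satisfy \eqref{bar} on $\{z\ge-D\}$. The function $b_0=z+D+1$ is a barrier as well, because $D_\tau b_0\le-1$ on $\{1\le b_0\le2\}$ by \eqref{slow}.

We apply the maximum principle in $\{z\ge-D\}$, where $0\le c\le C\nu$ in \eqref{qeq}. On the lateral boundary we have $\Theta(b_0)=1$. By \eqref{super} and the choice of $q(0)$,
\[
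q\lesssim\Theta(b)+\Theta(b_0)+e^{-n/2},\qquad1-q\lesssim\Theta(-b)+\Theta(b_0)+e^{-n/2}.
\]
Together with the two bounds in Lemma \ref{lem:conf}, this improves (P3).

\subsection{Decay of the deficit}
\begin{lem}\label{lem:def}
If $\e_0$ is small, then $\cD<\Lambda^2$ on $[0,T]$.
\end{lem}

\begin{proof}
\emph{Step 1: a differential inequality.}
The divergence of $w$ with respect to $dm$ is $O(\e)$ for $R\le3$. The function $F$ is bounded in $C^{1,1}$ as a function on $\R^3$, and it vanishes on the jump set of $q^*$. Two integrations by parts show that the viscous term is $O(\hat\nu)$. Therefore
\[
\partial_\tau\cD=\int(D_\tau F)\,\tilde q\,dm+O(\e\Lambda^2+\hat\nu).
\]
The complement of $\cB$ contributes $O(\e^{3.04})$ to the integral. On $\cB$ we use \eqref{Zeq} and \eqref{zetaeq}. The term with $\chi'$ has the good sign up to $O(\nu)$, since $D_\tau R>0$ on $\cB\cap\{2\le R\le3\}$. The terms proportional to $F$ add up to
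\[
\big(-2\mu\varpi-2(1-\mu)\varpi+o(1)\big)F=-(2\varpi+o(1))F,
\]
and $2\varpi\ge4/3$ here. For $R\ge2$ we have $\vt^2\simeq\e$, so the terms with $\tilde\phi$ and $m_i$ can be included in the remainder of \eqref{Zeq}. By \eqref{hbar} and Cauchy--Schwarz, this remainder contributes at most
\[
C\e^{1.52}\int_{\vt^2\gtrsim\e}\vt\,\bar h\,d\mu\lesssim\e^{1.52}|\log\e|^{1/2}\Lambda=o(1)\Lambda^2 .
\]
The term with $\tilde\phi$ on $\cS$ is a constant multiple of $\cQ(\tilde q\one_\cS)$. We conclude that
\begin{equation}\label{Dineq}
\partial_\tau\cD\le-\cD+C|\cQ(\tilde q\one_\cS)|+C\Lambda\big(|m_0(h)|+|m_1(h)|\big)+o(1)\Lambda^2 .
\end{equation}

\emph{Step 2: the limit equation.}
Suppose the lemma fails along a sequence $\e_0\to0$. For each member of the sequence, shift $\tau$ so that $\cD=\Lambda^2$ at $\tau=0$. Let $\Lambda_0$ be the value of $\Lambda$ at that time. Then $\Lambda/\Lambda_0\to1$ locally uniformly in $\tau$.

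Take $P\in C_c^\infty(-1,1)$ and $\varphi=\chi_0(R)P(\mu)$, where $\chi_0$ is supported in $(0.9,2)$ and equals $1$ near $R=1$. On the support of $\varphi$, the band is within $O(\e)$ of the unit sphere. In this step, constants may depend on $P$. Let $\delta_0$ be the Dirac mass. Since $D_\tau q^*=-\delta_0(Z)D_\tau Z$,
\[
\partial_\tau\int\varphi\tilde q\,dm=-3\int(1-\mu^2)P'h\,d\mu+\int\varphi\,\delta_0(Z)D_\tau Z\,dm+o(1)\Lambda .
\]
On $\{Z=0\}$ we use \eqref{Zeq}. By \eqref{sup}, we may replace $Y'\cT\tilde\phi$ with $U[\tilde\phi]\cdot\nabla Z$, with an error $O(\e^2)$. The flux of $U[\tilde\phi]$ through this curve is $-d(\hat s^2\tilde\phi)$. Hence
\begin{equation}\label{weak}
\partial_\tau\int\varphi\tilde q\,dm=\int P'\Big(\hat s^2\tilde\phi\big|_{Z=0}-3(1-\mu^2)h\Big)d\mu-\int P\big(m_0(h)+m_1(h)\mu\big)d\mu+o(1)\Lambda .
\end{equation}
The right side is $O(\Lambda)$, by \eqref{hbar} and the Hilbert--Schmidt bound. Also $\int\varphi\tilde q\,dm=\int Ph\,d\mu+o(1)\Lambda$. Along a subsequence, $h/\Lambda_0$ therefore converges weakly in $\cH$, at each time, to a bounded and weakly continuous function $h_\infty$. If the initial times stay bounded, $h_\infty$ starts from zero because initially $\cD\lesssim\e_0^4$, and we extend it by zero to the past.

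The measures $\Lambda_0^{-1}\tilde q\one_\cS\,dp$ converge to $h_\infty d\omega$ on the unit sphere. Their angular densities are dominated by $C\bar h/\Lambda_0$, which is bounded in $\cH$. By the Hilbert--Schmidt bound in Lemma \ref{lem:HS}, small neighbourhoods of the diagonal and of the poles contribute uniformly little, both to the term with $\tilde\phi$ in \eqref{weak} and to $\cQ$. Elsewhere the kernels are continuous, so we may pass to the limit. Then \eqref{weak} shows that $h_\infty$ solves \eqref{lin}, and Lemma \ref{lem:lin} gives $h_\infty=0$. It follows that at each time
\[
\Lambda_0^{-2}\cQ(\tilde q\one_\cS)\to0,\qquad\Lambda_0^{-1}m_i(h)\to0,
\]
and these quantities are locally uniformly bounded.

\emph{Step 3.}
Integrate \eqref{Dineq} over $[-1,0]$, or from the initial time if that is later than $-1$. By dominated convergence, $1=\cD(0)/\Lambda_0^2\le e^{-1}+o(1)$. This is a contradiction.
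\end{proof}

We have improved (P1)--(P5), and we have shown that $T<4$. As long as $\hat\nu\le\e^{3.05}$, the parameters $(a,\ell)$ stay in a compact set, so the solution of \eqref{mod} continues. Hence the argument can only stop when $\hat\nu=\e^{3.05}$. This proves Proposition \ref{prop}. \qed

\section{Proof of Theorem \ref{thmB}}

By \eqref{law} and the equality at $t_\nu$, we have $V(t_\nu)\to\infty$ as $\nu\to0$. The equation for $a$ gives
\[
t_\nu-t\simeq a(t)^{1-k/7}-a(t_\nu)^{1-k/7}.
\]
By \eqref{BS}, \eqref{slow} and Lemma \ref{lem:vel}, $\|u^\nu(t)\|_{L^\infty}\simeq V(t)$. By (P3) and (P5), the vorticity is at most $C\e_0^{-2}a^{k+1}$.

Let $T^*\in(0,\infty]$ be the lifespan of $u^0$, and let $t_*\le4$ be a limit point of $t_\nu$. If $t_*<T^*$, the convergence $u^\nu\to u^0$ contradicts $V(t_\nu)\to\infty$. If $t_*>T^*$, then $a$ is bounded on $[0,T^*)$ uniformly along the subsequence. The vorticity of $u^0$ is then bounded up to $T^*$, which is impossible. Hence
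\begin{equation}\label{tnu}
t_\nu\to T^*\le4 .
\end{equation}
Passing to the limit gives $\|u^0(t)\|_{L^\infty}\simeq(T^*-t)^{-k/(k-7)}$, which is the stated rate.

By \eqref{masses} and \eqref{slow}, $\|u_2\|^2\lesssim\e_0^{4.38}\lesssim\e_0\|u_{\rm in}\|^2$. On a fixed compact set, $u_1=O(V\e^3)$ for large $a$, and this tends to zero as $a\to\infty$. The last assertion follows by letting $\nu\to0$ and then $t\uparrow T^*$, if $\e_0$ is small depending on $\eta$. \qed

\section{Proof of Theorem \ref{thmA}}\label{sec:end}

From now on $k\ge17$. Let $V_1=V(t_\nu)$. At time $t_\nu$ we have $\nu=V\ell\e^{3.05}$. By \eqref{law}, this is comparable to $V_1^{-11.15-21.35/k}$, with constants depending on $\e_0$. Hence
\begin{equation}\label{V1}
\nu^{-1}\le C(\e_0)V_1^{12.41}.
\end{equation}
After $t_\nu$ we no longer use the moving frame.

\subsection{A weighted energy estimate}
\begin{lem}\label{lem:hardy}
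Let $\gamma(r)>0$ be smooth, and suppose that $\sigma=r\gamma'/\gamma$ is non-increasing with values in $[-\frac{k+1}4,\frac{3(k+1)}4]$. Then
\[
\int_{\R^d}\gamma|u|^2\simeq\int\gamma r^k\xi\phi\,dx .
\]
\end{lem}

\begin{proof}
Let $K=k+1$, and write $[f]=\int f\gamma r^kdx$. Since $\int u_r^2\,s\,ds=\int(\partial_s\phi)^2s^3ds$, the left side is a constant multiple of $[v^2+(\partial_s\phi)^2]$. Integration by parts gives
\[
[\xi\phi]=[v^2+(\partial_s\phi)^2]+[\sigma\phi v/r],\qquad2[f\phi v/r]=\big[(f(K-\sigma)-rf')\phi^2/r^2\big]
\]
for $f=f(r)$. The choice $f=1$ yields $[\phi^2/r^2]\lesssim[v^2]$, and so $[\xi\phi]\lesssim[v^2+(\partial_s\phi)^2]$. For the converse, use $v^2\ge K\phi v/r-K^2\phi^2/(4r^2)$ and $f=K+2\sigma$:
\[
[v^2]+2[\sigma\phi v/r]\ge\Big[\Big(\big(\tfrac K2+\sigma\big)(K-\sigma)-\tfrac{K^2}4\Big)\frac{\phi^2}{r^2}\Big]\ge0 .\qedhere
\]
\end{proof}

\subsection{The Morawetz inequality}
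Define $\rho\ge1$ by $\rho^\kappa=\e_0V_1$, and set
\[
g(r)=r^\kappa\big(1+r^2/\rho^2\big)^{-(\kappa+0.01)/2},\qquad M(t)=\int g\,r^k\xi\,dx .
\]
Thus $g\simeq r^\kappa$ for $r\le\rho$, and $g\simeq\rho^\kappa(\rho/r)^{0.01}$ for $r\ge\rho$. The increasing part of the weight discounts the old wake. The decreasing part detects outward transport. By Lemma \ref{lem:wake}, \eqref{near} and \eqref{masses},
\[
M(t_\nu)\lesssim\e_0^4+\rho^\kappa\e_0^3/V_1\lesssim\e_0^4 .
\]

\begin{lem}\label{lem:mor}
The solution is smooth and confined on $[t_\nu,t_\nu+1]$, and
\begin{equation}\label{mor}
\sup_{[t_\nu,t_\nu+1]}M+\int_{t_\nu}^{t_\nu+1}\!\!\int\frac gr\,r^k\xi\phi\,dx\,dt\lesssim\e_0^4 .
\end{equation}
\end{lem}

\begin{proof}
We argue by continuity, assuming confinement and $M\le\e_0^{3.99}$. Since $g\gtrsim1/r$ for $r\ge1/2$, \eqref{confhyp} holds. So Lemma \ref{lem:conf} preserves smoothness and confinement.

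Apply \eqref{BS} to the dyadic pieces of $\xi$ with $r'\le2r$, and use $\Gamma\lesssim1$ for the remaining sources. For $r\ge1/2$ this gives
\begin{equation}\label{phiend}
\phi\lesssim\e_0^{2.99}+\e_0^{0.39}\sum_{1/2\le2^j\le4r}2^{jk/5}g(2^j)^{-2/5}\lesssim\e_0^{0.39}(1+r/\rho)^{1+k/5}.
\end{equation}

Let $A=g'+kg/r$. The field $2g\,e_r-sA\,e_s$ is divergence free in $\R^d$, and $M$ is a positive constant times its scalar product with $u$. Therefore, with a constant $c>0$,
\[
\dot M=c\int_{\R^d}\big(2g'u_r^2-Au_s^2-sA'u_ru_s\big)+O(\nu M).
\]
We have $A\ge(k-1)g/r$ and $|A'|\lesssim g/r^2$. Moreover $g'\le-g/(200r)$ for $r\ge C_1\rho$, where $C_1$ depends only on $d$. We now fix $c_0$ so small that, for $s\le2c_0r$, the integrand is at most $-c(g/r)|u|^2$ when $r\ge C_1\rho$. For $s\le2c_0r$ and $r\le C_1\rho$, it is at most $C(g/r)|u|^2$.

In the region $s\ge2c_0r$ we have $\varrho\gtrsim\langle x\rangle+r'$ for every $x'\in\cC$. Then \eqref{ker} and \eqref{confhyp} give $|u|\lesssim\e_0^{2.99}\langle x\rangle^{-k-2}$. The integral of $(g/r)(1+s/r)|u|^2$ over this region is therefore $O(\e_0^5)$. Altogether,
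\[
\dot M+c\int_{\R^d}\frac gr|u|^2\le C\int_{\R^d}\gamma|u|^2+C\e_0^5+C\nu M,\qquad\gamma=\frac gr\big(1+r^2/\rho^2\big)^{-k/10}.
\]
Both $g/r$ and $\gamma$ satisfy the hypothesis of Lemma \ref{lem:hardy}, because $k\ge17$. By \eqref{phiend} we have $\gamma\phi\lesssim g$ on $\cC$, so the first term on the right is $O(M)$. Gr\"onwall's lemma gives \eqref{mor}, and this improves the assumed bound on $M$.
\end{proof}

\subsection{Conclusion}
Let $\rho_1=V_1^{0.99}$. Split $\xi=\xi_a+\xi_b+\xi_c$ according to whether $r\le\rho$, $\rho<r\le\rho_1$ or $r>\rho_1$. All time integrals below are over $[t_\nu,t_\nu+1]$.

By \eqref{phiend} and \eqref{mor}, the inner part has little energy:
\[
\|u_a\|^2\lesssim\e_0^{4.39}\lesssim\e_0\|u_{\rm in}\|^2 .
\]

The middle part is present only for a short time. Since $0\le\phi_b\le\phi$, \eqref{mor} gives
\[
\int\|u_b\|^2dt\lesssim\frac{\rho_1}{g(\rho_1)}\le C(\e_0)\frac{\rho_1^{1.01}}{V_1}=C(\e_0)V_1^{-0.0001}\longrightarrow0\qquad\text{as }\nu\to0 .
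\]

The outer part is controlled by the dissipation. By \eqref{green}, the Hardy--Littlewood--Sobolev inequality in $\R^5$ and interpolation,
\[
\|u_c\|^2\lesssim\|r^{k/2}\xi_c\|_{10/7}^2\lesssim\|r^{k/2}\xi_c\|_1^{4/5}\|\nabla u\|^{6/5}.
\]
By \eqref{mor} and $k\ge17$,
\[
\|r^{k/2}\xi_c\|_1\lesssim\frac1{\rho_1^{k/2}g(\rho_1)}\le C(\e_0)V_1^{-1-0.99\cdot8.49}\le C(\e_0)V_1^{-9.4}.
\]
By \eqref{energy} we have $\int\|\nabla u\|^{6/5}dt\lesssim\nu^{-3/5}$. With \eqref{V1} we conclude that
\[
\int\|u_c\|^2dt\le C(\e_0)V_1^{-7.52+7.446}\longrightarrow0\qquad\text{as }\nu\to0 .
\]

The energy is non-increasing. Hence, for every fixed $\sigma\in(0,1]$,
\[
\limsup_{\nu\to0}\|u^\nu(t_\nu+\sigma)\|^2\le\limsup_{\nu\to0}\frac1\sigma\int_{t_\nu}^{t_\nu+\sigma}\|u^\nu\|^2dt\le C\e_0\|u_{\rm in}\|^2 .
\]
Choose $\e_0$ so that $C\e_0\le\eta$. By \eqref{tnu} and Lemma \ref{lem:mor}, $u^\nu$ is smooth on $[0,T^*+\frac12]$ for small $\nu$. The lower bound for $t>T^*$ follows from \eqref{energy}, taking $\sigma=(t-T^*)/2$. For $t<T^*$, the convergence $u^\nu\to u^0$ in $C([0,t];H^1)$ shows that the dissipation vanishes. \qed

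\end{document}
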